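\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\Mass}{Mass}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{How many vertices does it take to test colorability?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If more than $\eps n^2$ edges must be deleted to make an $n$-vertex graph $k$-colorable, then a small random induced subgraph is already not $k$-colorable. How small the sample can be is one of the oldest questions in graph property testing. The best known bounds were $\widetilde O(k/\eps)$ and $\Omega(1/\eps)$, and they differed by logarithmic factors even for $k=2$. We show that the answer is $\Theta((\log k)^2/\eps)$, for all $k\ge2$ and all $\eps\le c/k$, with one-sided or two-sided error.

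The lower bound comes from a testing problem between two planted distributions, a setting also studied by Rush, Skerman, Wein and Yang. An Erd\H{o}s--R\'enyi null distribution cannot give it. The upper bound compares two independent views of a hidden coloring and bounds the information that they share. It holds for all constraint satisfaction problems of bounded arity over an alphabet of size $k$, and it also approximates the distance to satisfiability within a factor $1+\eta$.
\end{abstract}

\section{Introduction}

A graph on $n$ vertices is \emph{$\eps$-far} from being $k$-colorable if every assignment of $k$ colors to its vertices leaves more than $\eps n^2$ edges monochromatic. A random assignment shows that this can happen only when $\eps<1/(2k)$. R\"odl and Duke~\cite{RD} proved that such a graph has a subgraph of bounded size that is not $k$-colorable. Goldreich, Goldwasser and Ron~\cite{GGR}, in the paper that introduced graph property testing, showed that a random set of $\mathrm{poly}(k/\eps)$ vertices induces one. Alon and Krivelevich~\cite{AK} and Sohler~\cite{Sohler} improved the bound, and Blais and Seth~\cite{BS1} brought it down to $\widetilde O(k/\eps)$. The known lower bound is $\Omega(1/\eps)$~\cite{AK}.

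In their survey, Gishboliner and Shapira~\cite[Section~2.1]{GS} pose the problem of determining the optimal sample size. They single out three questions. Can the factors of $\log(1/\eps)$ be removed? Is the dependence on $k$ polynomial or polylogarithmic? Is there a lower bound $C_k/\eps$ with $C_k\to\infty$? We solve the problem, and so answer all three.

\begin{theorem}[Informal]\label{thm:informal}
To distinguish $k$-colorable graphs from graphs that are $\eps$-far from being $k$-colorable, it is necessary and sufficient to inspect $\Theta((\log k)^2/\eps)$ vertices.
\end{theorem}

The formal statement is Theorem~\ref{thm:color}.

\paragraph{A simple testing problem.}
The obvious hard instance is a planted coloring, tested against the null model $G(n,p)$. The null model is $\eps$-far from being $k$-colorable when $p$ is of order $k\eps$ or larger. But a first moment calculation shows that $G(s,p)$ stops being $k$-colorable once $s$ exceeds a constant multiple of $(k\log k)/p$. So this null model is exposed by $O((\log k)/\eps)$ vertices, however the coloring is planted.

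Rush, Skerman, Wein and Yang~\cite{RSWY} use no such null model when counting communities. They plant structure under \emph{both} hypotheses, and tune the two structures so that their simplest statistics agree. Our models share these features. Replace each vertex of the random graph by a large group of vertices, and give every member of the group its own random list of allowed colors. The frequency with which a color is allowed in a group is a hidden parameter. Under $\PP$, a few colors are allowed for the entire group, so the group can act as a single vertex. Under $\QQ$, no color is allowed for more than a small fraction of the group, so the group must spread over many colors, and conflicts become unavoidable. We can match about $\log k$ moments of the hidden frequencies. A tester must then see about $\log k$ members of one group before it learns anything. There are about $(\log k)/\eps$ groups, and the product of these two numbers is the bound in Theorem~\ref{thm:informal}.

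\paragraph{General constraint satisfaction problems.}
The upper bound uses nothing special about coloring. Theorem~\ref{thm:csp} says that, for any constraint satisfaction problem of fixed arity and alphabet size $k$, a sample of $s$ variables has the same optimum as the whole instance, up to a factor $1\pm\eta$ and an additive error $O_\eta((\log k)^2/s)$. This gives testers with $O((\log k)^2/\eps)$ samples for satisfiability and for hypergraph colorability. The previous bound for these problems, at fixed arity, was $\widetilde O(k/\eps)$~\cite{BS2}.

\subsection{Related Work and Open Problems}

\paragraph{Testing colorability and satisfiability.}
Satisfiability testing was introduced by Alon and Shapira~\cite{AS}. The bounds of~\cite{BS1,BS2} use the container method, which we do not use. Other work obtains a polylogarithmic dependence on $k$ at the price of a higher power of $1/\eps$~\cite{BHHS,FR}. For example, the tester of Fiat and Ron~\cite{FR} samples $\widetilde O((\log k)/\eps^7)$ vertices. For colorability this is no gain, because $1/\eps>k$. Additive approximation of the optimum is studied in~\cite{GGR,ADKK,MS}. Carenini and Seth~\cite{CS} recently showed that any tester for a dense graph property yields a distance estimator with polynomial loss.

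\paragraph{Planted-versus-planted testing.}
The paper~\cite{RSWY} proves lower bounds against low-degree polynomials for testing between two planted models. Sharp thresholds were later obtained in~\cite{SGSW}, and~\cite{KVWX} treats planted colorings with different numbers of colors. These results concern computation, and ours concern information. We take from~\cite{RSWY} the planted-versus-planted viewpoint, and we do not invoke its theorems. Remark~\ref{rem:r} gives the precise relation. Matching the moments of two priors by polynomial interpolation is a standard tool in lower bounds for support size estimation~\cite{RRSS,VV,WY}, and Lemma~\ref{lem:priors} is of that kind.

\paragraph{Ideas behind the upper bound.}
Coloring a new vertex by its best response to a colored sample goes back to~\cite{GGR}, and Mathieu and Schudy~\cite{MS} analyze this rule one vertex at a time. We control overfitting by mutual information, following~\cite{RZ,XR}, with the paired samples of Steinke and Zakynthinou~\cite{SZ}. Mutual information is combined with chaining in~\cite{AAV}. Splitting a function by magnitude and subsampling each part at its own rate appears in~\cite{HR}. Our telescoping sum of entropies is a relative of the pinning lemma~\cite{Mon,BRS}. Finally, \emph{clones}, meaning conditionally independent observations of one planted signal, are used in the reductions of~\cite{BBH,RSWY}. The step that we believe is new is to resample one clone from another. The resampled clone is still accurate, and its information cost can be summed over all scales without losing a logarithm.

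\paragraph{Open problems.}
We count vertices, and we do not bound running time. The adaptive edge-query complexity is not determined by our results, even for $k=2$, where it lies between $\Omega(\eps^{-3/2})$~\cite{BT} and $O(\eps^{-2})$. We also do not know the best dependence on the arity and on $\eta$ in Theorem~\ref{thm:csp}.

\section{Main results}

Logarithms are natural unless a base is shown. The letters $c$ and $C$, when they denote constants, denote positive absolute constants. We have not tried to optimize them.

\subsection{Testing from a sample of vertices}

\begin{definition}
A \emph{$(k,\eps)$-tester} is a randomized algorithm that is given $n$ and may query pairs of vertices of a graph on $[n]$, possibly adaptively. It must accept every $k$-colorable graph with probability at least $2/3$, and reject every graph that is $\eps$-far from being $k$-colorable with probability at least $2/3$. It has \emph{one-sided error} if it always accepts $k$-colorable graphs. Its \emph{sample complexity} is the largest number of vertices that occur in its queries, over all $n$, all inputs and all runs.
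\end{definition}

\begin{theorem}[Colorability]\label{thm:color}
There are constants $c,C>0$ such that the following hold for all $k\ge2$ and $\eps\in(0,1)$.
\begin{itemize}
\item If $\eps\le c/k$, then every $(k,\eps)$-tester has sample complexity greater than $c(\log k)^2/\eps$.
\item If $G$ is $\eps$-far from being $k$-colorable and $s\ge C(\log k)^2/\eps$, then with probability at least $9/10$, the subgraph induced by $s$ independent uniform vertices is not $k$-colorable. Hence there is a $(k,\eps)$-tester with one-sided error and sample complexity $O((\log k)^2/\eps)$.
\end{itemize}
\end{theorem}

Some condition of the form $\eps\le c/k$ is needed in the first part, since no graph is $1/(2k)$-far from being $k$-colorable.

\subsection{Model formulation}

It is convenient to allow weights on the variables.

\begin{definition}[Constraint system]
Let $d,k\ge2$. A \emph{constraint system} of arity $d$ consists of a finite set $V$ of variables and a symmetric function $\phi:(V\times[k])^d\to\{0,1\}$ that vanishes whenever two of its $d$ variables coincide. The value $1$ marks a violation. For a probability measure $\mu$ on $V$, let
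\[
\val(\mu)=\min_{\sigma:V\to[k]}\ \sum_{v_1,\dots,v_d\in V}\mu(v_1)\cdots\mu(v_d)\,
\phi\big((v_1,\sigma(v_1)),\dots,(v_d,\sigma(v_d))\big).
\]
We write $\mu_s$ for the empirical measure of independent samples $X_1,\dots,X_s\sim\mu$.
\end{definition}

A graph defines a system with $d=2$, in which a violation is a monochromatic edge. If $\mu$ is uniform, then the graph is $\eps$-far from being $k$-colorable exactly when $\val(\mu)>2\eps$.

\begin{theorem}[General constraint systems]\label{thm:csp}
For every constraint system, every $\mu$, every $s\ge1$ and every $\eta\in(0,1]$, with probability at least $9/10$,
\[
|\val(\mu_s)-\val(\mu)|\le\eta\val(\mu)+\frac{Cd^5(\log k)^2}{\eta^3s}.
\]
\end{theorem}

\begin{corollary}\label{cor:apps}
\leavevmode
\begin{enumerate}[(a)]
\item Consider instances with $n$ variables over $[k]$ and at most one constraint on each set of $d$ variables. A sample of $O((\log k)^2/\eps)$ variables distinguishes, with one-sided error, satisfiable instances from those in which every assignment violates more than $\eps n^d$ constraints. This includes $k$-colorability of $d$-uniform hypergraphs.
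\item For $\eta\in(0,1]$, a sample of $O((\log k)^2/(\eta^4\eps))$ vertices distinguishes graphs that are not $\eps$-far from being $k$-colorable from graphs that are $(1+\eta)\eps$-far.
\item Bipartiteness can be tested with $O(\eps^{-2})$ non-adaptive edge queries.
\end{enumerate}
\end{corollary}

Part (c) matches the non-adaptive lower bound $\Omega(\eps^{-2})$ of Bogdanov and Trevisan~\cite{BT}.

\subsection{The two planted models}\label{sec:models}

We now define the models for the lower bound. Here $k$ is larger than a suitable absolute constant $k_0$. Put
\[
\beta=10^{-4},\qquad L=\Big\lfloor\frac{\log k}{44}\Big\rfloor,\qquad
m=\Big\lfloor\frac{\log_2k}{4}\Big\rfloor,\qquad N=\Big\lfloor\frac{km}{2}\Big\rfloor,\qquad \Lambda=100\log k.
\]
For large $k$ we have
\begin{equation}\label{eq:N}
\tfrac16k\log k\le N\le k^2,\qquad\text{and hence}\qquad \Lambda\le600N/k.
\end{equation}

\begin{lemma}\label{lem:priors}
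There are finitely supported probability measures $\nu_\PP,\nu_\QQ$ on $[0,1]$ with the same first $L$ moments, such that $\nu_\PP(\{1\})\ge k^{-1/4}$ and $\nu_\QQ([0,\beta])=1$.
\end{lemma}

A \emph{template} is a finite loopless graph together with a probability measure on its nodes, which we call their weights. Nodes of weight zero are discarded. The \emph{value} of a template is the quantity $\val$ for its coloring constraints and its weights. A template generates a graph on $[n]$: each vertex independently picks a node according to the weights, and two vertices are adjacent if their nodes are adjacent.

\begin{definition}[List templates]\label{def:templates}
Let $\nu$ be a prior on $[0,1]$ and let $0<\delta\le1/2$. Draw $x_{gc}\sim\nu$ independently for $g\in[N]$ and $c\in[k]$. Both templates below contain the following nodes.
\begin{itemize}
\item The \emph{palette} is a clique $p_1,\dots,p_k$, in which each node has weight $1/(2k)$.
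\item For $g\in[N]$, \emph{group} $g$ has one node $(g,S)$ for each list $S\subseteq[k]$. This node is adjacent to $p_c$ exactly when $c\notin S$. Its weight is $\frac{\delta}{N}\prod_{c\in S}x_{gc}\prod_{c\notin S}(1-x_{gc})$.
\end{itemize}
In the \emph{dense template}, $\delta=1/2$. We draw $F\sim G(N,1/2)$ and join all of group $g$ to all of group $g'$ whenever $gg'\in F$.

In the \emph{block template}, $\delta\le k^{-3}$. We add $k$ disjoint cliques, called \emph{blocks}, each with $k$ nodes of weight $(1/2-\delta)/k^2$. Independently for each block node and each group, with probability $1/2$ we join the node to the whole group. We again write $F$ for these random choices.

In both cases $F$ is independent of $(x_{gc})$, and there are no other edges.
\end{definition}

\begin{definition}[The models $\PP$ and $\QQ$]\label{def:PQ}
Let $\gamma=\beta^2/4$ and $\eps\le\gamma/(3k)$.
\begin{itemize}
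\item If $\eps>k^{-4}/120$, take the disjoint union of $T=\lfloor\gamma/(3k\eps)\rfloor$ independent dense templates, and divide all weights by $T$. Note that $1\le T\le k^3$.
\item If $\eps\le k^{-4}/120$, take the block template with $\delta=120k\eps$.
\end{itemize}
Then generate a graph on $[n]$ from this template. We call the resulting model $\PP$ when $\nu=\nu_\PP$, and $\QQ$ when $\nu=\nu_\QQ$.
\end{definition}

\subsection{Proof overview}

\paragraph{The lower bound.}
We check that the template is $k$-colorable under $\PP$, that its value is at least $3\eps$ under $\QQ$, and that the two models look the same until some group has been sampled more than $L$ times.

\paragraph{Main quantity to bound: the cost of a new variable.}
For the upper bound, take an optimal assignment for $X_1,\dots,X_s$, and give one new variable its cheapest value. If the new variable costs about as much as an average old one, then the optimum hardly changes from $s$ to $s+1$. Summing these changes over all larger sample sizes compares $\val(\mu_s)$ with $\val(\mu)$. The difficulty is that the assignment was fitted to the old variables. The next proposition bounds the effect of this fitting in an abstract setting. In it, the variables come in $s$ pairs, and $\xi_i$ says which member of the $i$th pair is old.

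\begin{proposition}[General bound]\label{prop:general}
Let $\xi$ be uniform on $\{0,1\}^s$, let $\Omega$ be a finite set, and let $k\ge 2$. For each value of $\xi$, let $\rho_\xi$ be a probability measure on $\Omega$ with entropy at least $\log|\Omega|-K$. Fix sets $A_{v,c}\subseteq\Omega$ for $v\in[s]\times\{0,1\}$ and $c\in[k]$, and put
\[
\ell(v)=\min_{c\in[k]}\rho_\xi(A_{v,c}).
\]
Then, for every $\eta\in(0,1]$,
\[
\E\sum_{i=1}^s\ell(i,1-\xi_i)\le(1+\eta)\,\E\sum_{i=1}^s\ell(i,\xi_i)+\frac{CK\log k}{\eta^3}.
\]
\end{proposition}

The error term does not depend on $s$ or on $|\Omega|$. In our application $K=(d-1)\log(2k)$.

\paragraph{Properties of clones.}
To see the values of $\ell$ that are of order $2^{-j}$, it is enough to draw about $2^j\log k$ points from $\rho_\xi$. Each point reveals at most $K$ nats about $\xi$. Using only this, we would lose $K\log k$ at every scale $j$, and the number of scales would enter the bound. We instead draw a batch of points, forget $\xi$, and draw a second batch from the posterior given the first. Section~\ref{sec:clones} shows the following.
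\begin{itemize}
\item The second batch estimates $\ell$ with at most three times the error of a true batch, and it reveals about $\xi$ only what two true batches reveal about each other (Lemma~\ref{lem:resample}).
\item This shared information, measured per point, sums to at most $2K$ over all scales (Lemma~\ref{lem:telescope}).
\end{itemize}

\paragraph{Putting it all together.}
Section~\ref{sec:clones} proves Proposition~\ref{prop:general}, and Section~\ref{sec:proof} proves the two theorems. Two elementary lemmas and Corollary~\ref{cor:apps} are proved in Section~\ref{sec:additional}.

\section{The information shared by two clones}\label{sec:clones}

We work in the setting of Proposition~\ref{prop:general}. A \emph{batch} of size $t$ is a sequence $Z\in\Omega^t$ whose entries, given $\xi$, are independent with law $\rho_\xi$. Two batches are \emph{clones} if they have the same size and are independent given $\xi$. Let $H(t)$ be the unconditional entropy of a batch of size $t$. The mutual information between two clones of size $t$ is then
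\[
J(t)=2H(t)-H(2t).
\]

\subsection{Resampling a clone}

\begin{lemma}\label{lem:telescope}
For every integer $\theta\ge1$, the sizes $t_j=\theta2^j$ satisfy $\sum_{j\ge0}J(t_j)/t_j\le2K$.
\end{lemma}

\begin{proof}
Conditioning on $\xi$ can only reduce entropy, so $\log|\Omega|-K\le H(t)/t\le\log|\Omega|$ for all $t$. Since
\[
\frac{J(t_j)}{t_j}=2\left(\frac{H(t_j)}{t_j}-\frac{H(t_{j+1})}{t_{j+1}}\right),
\]
every partial sum telescopes to at most $2K$.
\end{proof}

\begin{lemma}\label{lem:resample}
Let $Z$ be a batch of size $t$. There is a random element $\widetilde Z$ of $\Omega^t$, defined jointly with $\xi$, such that $I(\xi;\widetilde Z)\le J(t)$ and, for all real functions $a$ and $f$,
\[
\E|f(\widetilde Z)-a(\xi)|\le3\,\E|f(Z)-a(\xi)|.
\]
\end{lemma}

\begin{proof}
Let $Z'$ be a clone of $Z$. Given $Z'$, draw $\widetilde Z$ from the conditional law of $Z$ given $Z'$, independently of everything else. Then $(\widetilde Z,Z')$ has the same law as $(Z,Z')$, and $\xi\to Z'\to\widetilde Z$ is a Markov chain. By data processing,
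\[
I(\xi;\widetilde Z)\le I(Z';\widetilde Z)=I(Z';Z)=J(t).
\]
The equality of laws also gives
\[
\E|f(\widetilde Z)-f(Z')|=\E|f(Z)-f(Z')|\le2\,\E|f(Z)-a(\xi)|.
\]
Adding $\E|f(Z')-a(\xi)|=\E|f(Z)-a(\xi)|$ completes the proof.
\end{proof}

The pairs $(\xi,Z)$ and $(\xi,\widetilde Z)$ are two planted models with the same signal law and the same observation law. They may be far apart in total variation. The lemma says that any function of the signal that can be recovered in the first model can also be recovered in the second, by the same estimator.

Next we convert a bound on information into a bound on overfitting. For a function $g$ on $[s]\times\{0,1\}$, define
\[
\Gap(g)=\sum_{i=1}^s\big(g(i,1-\xi_i)-g(i,\xi_i)\big),\qquad
\Mass(g)=\sum_{i=1}^s\big(g(i,0)+g(i,1)\big).
\]
Both are linear in $g$, and $|\Gap(g)|\le\Mass(|g|)$.

\begin{lemma}\label{lem:dv}
Let $Y$ be a random variable with finitely many values, and let $g$ be a function with values in $[0,b]$ that is determined by $Y$. Then for every $\kappa>0$,
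\[
\E\big[\Gap(g)-\kappa\Mass(g)\big]\le\frac b\kappa\,I(\xi;Y).
\]
\end{lemma}

\begin{proof}
Put $R(\xi,Y)=\frac\kappa b(\Gap(g)-\kappa\Mass(g))$. For fixed $g$ and uniform $\xi$, the variable $\Gap(g)$ is a sum of independent signs whose squared coefficients add up to
\[
\sum_i\big(g(i,0)-g(i,1)\big)^2\le b\Mass(g).
\]
The inequality $\cosh y\le e^{y^2/2}$ therefore shows that $e^R$ has mean at most $1$ under the product of the marginal laws of $\xi$ and $Y$. The Donsker--Varadhan inequality gives $\E R\le I(\xi;Y)$ under the joint law.
\end{proof}

\subsection{Summing over scales}

For $j\ge0$ and $y\in[0,1]$, let
\[
h_j(y)=\min(y,2^{-j})-\min(y,2^{-j-1}).
\]
The function $h_j$ is $1$-Lipschitz, takes values in $[0,2^{-j}]$, and vanishes for $y\le2^{-j-1}$. Also $\sum_jh_j(y)=y$. The following lemma is proved in Section~\ref{sec:additional}.

\begin{lemma}\label{lem:accuracy}
Let $\theta\ge4$ be even and let $t_j=\theta2^j$. Let $z_1,\dots,z_k\in[0,1]$ have minimum $z$. Suppose that $N_{j,c}\sim\Bin(t_j,z_c)$, with arbitrary dependence, and put $\hat z_j=\min_cN_{j,c}/t_j$. Then
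\[
\sum_{j\ge0}\E|h_j(\hat z_j)-h_j(z)|\le50\,z\sqrt{\frac{\log(2k)}{\theta}}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Let $\kappa=\eta/21$, $\theta=2\lceil1250\log(2k)/\kappa^2\rceil$ and $t_j=\theta2^j$. For a sequence $Z$ of points of $\Omega$, let $\ell_Z(v)$ be the minimum over $c$ of the fraction of entries of $Z$ that lie in $A_{v,c}$. Let $Z_j$ be a batch of size $t_j$, and put
\[
e_j(v)=\E\big|h_j(\ell_{Z_j}(v))-h_j(\ell(v))\big|.
\]
Applying Lemma~\ref{lem:accuracy} conditionally on $\xi$, we get
\begin{equation}\label{eq:errors}
\sum_{j\ge0}e_j(v)\le\kappa\,\E\,\ell(v)\qquad\text{for each }v\in[s]\times\{0,1\}.
\end{equation}

Let $\widetilde Z_j$ be given by Lemma~\ref{lem:resample}, and put $g_j(v)=h_j(\ell_{\widetilde Z_j}(v))$. For each fixed $v$, that lemma gives $\E|g_j(v)-h_j(\ell(v))|\le3e_j(v)$. By Lemma~\ref{lem:dv} with $Y=\widetilde Z_j$ and $b=2^{-j}=\theta/t_j$,
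\begin{align*}
\E\big[\Gap(h_j\circ\ell)-\kappa\Mass(h_j\circ\ell)\big]
&\le\E\big[\Gap(g_j)-\kappa\Mass(g_j)\big]+3(1+\kappa)\Mass(e_j)\\
&\le\frac\theta\kappa\cdot\frac{J(t_j)}{t_j}+6\Mass(e_j).
\end{align*}
Sum over $j$. By Lemma~\ref{lem:telescope} and~\eqref{eq:errors},
\[
\E\Gap(\ell)\le7\kappa\,\E\Mass(\ell)+\frac{2\theta K}{\kappa}.
\]
Since $7\kappa=\eta/3$, this says that
\[
\Big(1-\frac\eta3\Big)\E\sum_i\ell(i,1-\xi_i)\le\Big(1+\frac\eta3\Big)\E\sum_i\ell(i,\xi_i)+\frac{2\theta K}{\kappa}.
\]
Finally, $(1+\eta/3)/(1-\eta/3)\le1+\eta$ for $\eta\le1$, and $\theta/\kappa\le C(\log k)/\eta^3$.
\end{proof}

\section{Proof of Theorems~\ref{thm:color} and~\ref{thm:csp}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
\emph{Hard regime.} Suppose that a $(k,\eps)$-tester has sample complexity $s\le c(\log k)^2/\eps$. We start with two observations about a graph generated from a template.

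First, the vertices choose their nodes independently. Each time the tester touches a new vertex, it therefore receives a fresh sample from the template. So its whole view can be simulated from the graph induced on $s$ independent samples.

Second, suppose that the template has value at least $3\eps$. Take any coloring of the generated graph, and give each node the color of a uniformly random vertex that chose it, independently. This preserves the expected number of monochromatic edges. Hence twice the least number of monochromatic edges, divided by $n^2$, is at least the value of the template under the empirical weights. The value is continuous in the weights. So the graph is $\eps$-far from being $k$-colorable with probability tending to $1$ as $n\to\infty$.

Now let $k>k_0$, and consider the models of Definition~\ref{def:PQ}. We use three facts, which are Lemmas~\ref{lem:complete}, \ref{lem:sound} and~\ref{lem:tv} at the end of this section.
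\begin{enumerate}[(i)]
\item Under $\PP$, the template is $k$-colorable with probability at least $0.99$.
\item Under $\QQ$, the template has value at least $3\eps$ with probability at least $0.99$.
\item The laws under $\PP$ and $\QQ$ of the graph induced on $s$ samples are within total variation distance $1/k$.
\end{enumerate}
By (i), the tester accepts with probability at least $0.66$ under $\PP$. By (ii), it accepts with probability at most $0.36$ under $\QQ$ when $n$ is large. This contradicts (iii).

For $2\le k\le k_0$, we compare two fixed templates. The first is a clique on $k$ nodes of equal weight. The second is a clique on $k+1$ nodes, with one node of weight $\delta=3k\eps$ and the others of weight $(1-\delta)/k$. If $c\le1/(6k_0)$, then $\delta\le1/(2k)$, and the second template has value $2\delta(1-\delta)/k\ge3\eps$. The two samples can be coupled to agree except with probability $s\delta\le3ck_0(\log k_0)^2$. This is less than $1/10$ for small $c$, and we again have a contradiction.

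\bigskip
\noindent\emph{Easy regime.} Let $\mu$ be uniform on the vertices of $G$, so that $\val(\mu)>2\eps$. Apply Theorem~\ref{thm:csp} with $d=2$ and $\eta=1/2$. If $s$ is at least a large constant times $(\log k)^2/\eps$, then $\val(\mu_s)>0$ with probability at least $9/10$. In that case the sampled vertices induce a graph that is not $k$-colorable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Write $v_s=\E\val(\mu_s)$. Let $\sigma_s$ be an optimal assignment for $\mu_s$, with ties broken by a fixed rule, and write $Y_i=(X_i,\sigma_s(X_i))$. The cost of the cheapest value for a variable $w$ is
\[
\ell_s(w)=\min_{c\in[k]}\ \frac1{s^{d-1}}\sum_{i_1,\dots,i_{d-1}\in[s]}\phi\big((w,c),Y_{i_1},\dots,Y_{i_{d-1}}\big).
\]
Let $\lambda_s=\E\,\ell_s(X_{s+1})$. Choosing $c=\sigma_s(X_i)$ in the minimum shows that
\begin{equation}\label{eq:train}
\frac1s\sum_{i=1}^s\ell_s(X_i)\le\val(\mu_s).
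\end{equation}

\medskip
\noindent\emph{The cost of a new variable.} We claim that, with $\Gamma=Cd(\log k)^2$,
\begin{equation}\label{eq:new}
\lambda_s\le(1+\eta)v_s+\frac{\Gamma}{\eta^3s}\qquad\text{for all }s\ge1\text{ and }\eta\in(0,1].
\end{equation}
Draw $U_{i,b}\sim\mu$ independently for $(i,b)\in[s]\times\{0,1\}$. Let $\xi$ be uniform and independent of $U$, and realize the sample as $X_i=U_{i,\xi_i}$. The variables $U_{i,1-\xi_i}$ then have law $\mu$ and are independent of the sample.

Condition on $U$, and let $\Omega=([s]\times\{0,1\}\times[k])^{d-1}$. Let $\rho_\xi$ be the law of $d-1$ independent triples $(i,\xi_i,\sigma_s(X_i))$, each with $i$ uniform in $[s]$. This measure is uniform on $s^{d-1}$ points, so its entropy is $\log|\Omega|-K$ with $K=(d-1)\log(2k)$. For $v\in[s]\times\{0,1\}$, let
\[
A_{v,c}=\Big\{(i_a,b_a,c_a)_{a=1}^{d-1}:\ \phi\big((U_v,c),(U_{i_1,b_1},c_1),\dots,(U_{i_{d-1},b_{d-1}},c_{d-1})\big)=1\Big\}.
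\]
These sets do not depend on $\xi$, and $\min_c\rho_\xi(A_{v,c})=\ell_s(U_v)$. Apply Proposition~\ref{prop:general}, average over $U$, and use~\eqref{eq:train}. This proves~\eqref{eq:new}.

\medskip
\noindent\emph{Adding one variable.} Put $B_s=s^d\val(\mu_s)$. We claim that
\begin{equation}\label{eq:increment}
0\le B_{s+1}-B_s\le d\,s^{d-1}\ell_s(X_{s+1}).
\end{equation}
The lower bound holds because $\phi\ge0$. For the upper bound, give positions $1,\dots,s$ their values under $\sigma_s$, and give position $s+1$ its cheapest value. Tuples that use position $s+1$ twice contribute nothing. So the number of violated ordered tuples of positions is $B_s+ds^{d-1}\ell_s(X_{s+1})$. Two positions that hold the same variable may now have different values. To repair this, give each sampled variable the value at a uniformly random one of its positions, independently. This preserves the expected number of violations, because $\phi$ vanishes when a variable is repeated. This proves~\eqref{eq:increment}.

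\medskip
\noindent\emph{Expectation.} Fix $s$ and $\eta$. For $u\ge s$, let $\eta_u=\frac{\eta}{5d}(s/u)^{1/4}$. Since $(u+1)^d\ge u^d+du^{d-1}$, the bounds~\eqref{eq:increment} and~\eqref{eq:new} give
\[
v_{u+1}\le\frac{uv_u+d\lambda_u}{u+d}\le\Big(1+\frac{d\eta_u}{u}\Big)v_u+\frac{d\,\Gamma}{\eta_u^3u^2}.
\]
From $\sum_{u\ge s}u^{-5/4}\le5s^{-1/4}$ we get
\[
\sum_{u\ge s}\frac{d\eta_u}{u}\le\eta,\qquad\qquad
\sum_{u\ge s}\frac{d\,\Gamma}{\eta_u^3u^2}\le\frac{625\,d^4\Gamma}{\eta^3s}.
\]
The function $\val$ is continuous and bounded, so $v_u\to\val(\mu)$ by the law of large numbers. Iterating the recursion gives $\val(\mu)\le e^\eta\big(v_s+625d^4\Gamma/(\eta^3s)\big)$. On the other hand, using an optimal assignment for $\mu$ on the sample shows that $v_s\le\val(\mu)$. Thus
\begin{equation}\label{eq:mean}
(1-\eta)\val(\mu)-\frac{625\,d^4\Gamma}{\eta^3s}\le v_s\le\val(\mu).
\end{equation}

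\medskip
\noindent\emph{Variance.} The theorem is trivial for $s=1$, so let $s\ge2$. By the Efron--Stein inequality and symmetry, $\Var B_s\le s\,\E(B_s-B_{s-1})^2$. Now use~\eqref{eq:increment}, the bound $\ell_{s-1}^2\le\ell_{s-1}$, and~\eqref{eq:new} with $\eta=1$. We obtain
\[
\Var\val(\mu_s)\le\frac{d^2\lambda_{s-1}}{s}\le\frac{2d^2}{s}\Big(\val(\mu)+\frac\Gamma s\Big).
\]
By Chebyshev's inequality, with probability at least $9/10$,
\[
|\val(\mu_s)-v_s|\le\sqrt{\frac{20d^2}{s}\Big(\val(\mu)+\frac\Gamma s\Big)}
\le\eta\Big(\val(\mu)+\frac\Gamma s\Big)+\frac{5d^2}{\eta s}.
\]
Combine this with~\eqref{eq:mean}, and replace $\eta$ by $\eta/2$.
\end{proof}

It remains to prove the three facts used in the hard regime. We use the notation of Section~\ref{sec:models}. Terms written $o(\cdot)$ refer to $k\to\infty$ and are uniform in $\eps$.

\begin{lemma}\label{lem:complete}
Under $\PP$, the template is $k$-colorable with probability $1-o(1)$.
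\end{lemma}

\begin{proof}
Consider one dense template or the block template. Give $p_c$ the color $c$. If $x_{gc}=1$, then no node of group $g$ with positive weight is adjacent to $p_c$. We color the groups in order, using a single color for each group.

Call a color \emph{open} if fewer than $m$ earlier groups have received it. Since $N\le km/2$, at least $k/2$ colors are open at every step. Group $g$ may take an open color $c$ if $x_{gc}=1$ and, in the dense template, no earlier group of color $c$ is joined to $g$. Given the earlier steps, these events are independent for different open colors. Each has probability at least $k^{-1/4}2^{-m}\ge k^{-1/2}$. So a step fails with probability at most $e^{-\sqrt k/2}$. The model has at most $k^5$ groups in total, so all steps succeed with probability $1-o(1)$. This settles the case of dense templates.

In the block template we must also color the blocks, and we have not yet looked at $F$. Call a block node \emph{compatible} with $c$ if it is joined to no group of color $c$. These events are independent over nodes and colors, and each has probability at least $2^{-m}\ge k^{-1/4}$. We need a perfect matching between the nodes of each block and their compatible colors. If a block has none, then Hall's theorem gives a set of nodes and a set of colors, both nonempty and of total size $k+1$, with no compatible pair. Summing over the size $a$ of the smaller set, the probability of this is at most
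\[
2\sum_{a\ge1}k^{2a}\exp\big(-k^{-1/4}\,ak/2\big)=o(1/k).
\]
A union bound over the $k$ blocks finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sound}
Under $\QQ$, the template has value at least $3\eps$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Consider one dense template or the block template, and any assignment of colors to its nodes. The \emph{cost} of the assignment is the total weight of ordered pairs of adjacent nodes with the same color. Each group has weight $u=\delta/N$. Let $q_{gc}$ be the fraction of the weight of group $g$ that receives color $c$. Put $b_c=\beta$ if color $c$ appears on the palette, and $b_c=1$ otherwise. Let
\[
y_{gc}=\min(q_{gc},b_c),\qquad W_c=\sum_{g\in[N]}y_{gc}.
\]

Suppose that $p_{c'}$ has color $c$. The fraction of group $g$ that is not adjacent to $p_{c'}$ is $x_{gc'}\le\beta$. So a fraction at least $q_{gc}-y_{gc}$ of the group is in conflict with $p_{c'}$. Summing over $g$ and $c$, the cost is at least $\frac u{2k}(N-\sum_cW_c)$. Hence either the cost is at least $\delta/(4k)$, or
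\begin{equation}\label{eq:W}
\sum_cW_c\ge N/2.
\end{equation}
The first alternative is stronger than the bounds we prove below, so we assume~\eqref{eq:W}.

\medskip
\noindent\emph{Dense template.} With probability $1-o(k^{-3})$, the graph $F$ has the following property: every set of $z$ groups spans at least $z(z-\Lambda)/4$ ordered adjacent pairs. This is trivial for $z\le\Lambda$. For $z>\Lambda$, Hoeffding's inequality shows that a given set spans fewer than $\frac14\binom z2$ edges with probability at most $e^{-z(z-1)/16}\le k^{-6z}$, and there are at most $k^{2z}$ such sets.

If more than $\beta^2k$ colors are missing from the palette, then the palette has more than $\beta^2k$ monochromatic edges, and the cost is at least $\beta^2/(4k)=\gamma/k$. Otherwise $\sum_cb_c^2\le2\beta^2k$. Fix $c$, and select each group $g$ independently with probability $y_{gc}/b_c$. Apply the property of $F$ to the selected set and take expectations. By Jensen's inequality,
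\[
\sum_{(g,g'):\,gg'\in F}y_{gc}\,y_{g'c}\ge\frac{W_c(W_c-b_c\Lambda)}4\ge\frac{W_c^2-b_c^2\Lambda^2}8.
\]
Sum over $c$. By Cauchy--Schwarz, \eqref{eq:W} and~\eqref{eq:N}, the cost is at least
\[
\frac{u^2}8\Big(\frac{N^2}{4k}-2\beta^2k\Lambda^2\Big)\ge\frac{u^2N^2}{40k}=\frac1{160k}\ge\frac\gamma k.
\]
So with probability $1-o(1)$, each of the $T\le k^3$ dense templates has value at least $\gamma/k$. Their rescaled union then has value at least $T\cdot T^{-2}\gamma/k\ge3\eps$.

\medskip
\noindent\emph{Block template.} A \emph{transversal} is a choice of one node from each block. With probability $1-o(1)$, for every transversal, all but at most $\Lambda$ groups are joined to at least $k/4$ of its nodes. Indeed, a given group fails for a given transversal with probability at most $e^{-k/8}$, independently of the other groups. The union bound is $k^k(Ne^{-k/8})^{\lceil\Lambda\rceil}=o(1)$.

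Every palette node and every block node has weight at least $1/(4k^2)$. If the palette or a block contains a monochromatic edge, then the cost is at least $1/(16k^4)\ge\delta/(16k)$. Otherwise $b_c=\beta$ for all $c$, and the block nodes of each color form a transversal. The exceptional groups for color $c$ contribute at most $\beta\Lambda$ to $W_c$. By~\eqref{eq:W} and~\eqref{eq:N}, the edges between groups and blocks therefore cost at least
\[
\frac{u}{4k^2}\cdot\frac k4\sum_c(W_c-\beta\Lambda)\ge\frac{\delta}{16k}\Big(\frac12-600\beta\Big)\ge\frac\delta{40k}=3\eps.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tv}
If $s\le c(\log k)^2/\eps$ for a small enough constant $c$, then the laws under $\PP$ and $\QQ$ of the graph induced on $s$ independent samples are within total variation distance $1/k$.
\end{lemma}

\begin{proof}
Reveal $F$, in every copy of the template. For each sample, reveal which palette node or block node it is, or which group it belongs to. The total weight of a group does not depend on $(x_{gc})$. So the revealed information is independent of $(x_{gc})$ and has the same law in both models. Let $n_g$ be the number of samples in group $g$.

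All that remains to be seen is the lists. For each group $g$ and color $c$, consider the $n_g$ bits that say which sampled members of $g$ have $c$ in their list. These strings are conditionally independent for different pairs $(g,c)$. A given string with $a$ ones has probability
\[
\int x^a(1-x)^{n_g-a}\,d\nu(x).
\]
If $n_g\le L$, this is the same for $\nu_\PP$ and $\nu_\QQ$. So the total variation distance is at most the probability that $n_g>L$ for some $g$.

There are at most $k^5$ groups. Each has weight $1/(2NT)$ in the dense case and $120k\eps/N$ in the block case. By~\eqref{eq:N} and $T\ge\gamma/(6k\eps)$, this weight is at most $u_*=18\eps/(\gamma\log k)$ in both cases. Recall that $L+1\ge(\log k)/44$. For small enough $c$ we therefore have $esu_*/(L+1)\le e^{-264}$, and the probability in question is at most
\[
k^5\binom{s}{L+1}u_*^{L+1}\le k^5\Big(\frac{esu_*}{L+1}\Big)^{L+1}\le k^5\cdot k^{-6}.\qedhere
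\]
\end{proof}

\begin{remark}\label{rem:r}
After the conditioning in this proof, the list bits are independent Bernoulli variables with hidden means. This is the form of the binary observation model of~\cite{RSWY}. That paper compares two such models through recursively defined coefficients $r_\alpha$, indexed by graphs $\alpha$, and arranges that $r_\alpha=0$ on forests. Here the bits that share a hidden mean form a star centered at a palette node. Our priors make $r_\alpha$ vanish on nonempty stars with at most $L$ edges, and by independence on all their unions. We push the cancellation far enough that no nonconstant term survives, which is why we obtain a bound for all tests.
\end{remark}

\section{Additional proofs}\label{sec:additional}

\subsection{Proof of Lemma~\ref{lem:priors}}

Let $y_j=\beta j/L$ for $0\le j\le L$. By Lagrange interpolation, every polynomial $f$ of degree at most $L$ satisfies
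\[
f(1)=\sum_{j=0}^La_jf(y_j),\qquad\text{where}\quad a_j=\prod_{i\ne j}\frac{1-y_i}{y_j-y_i}.
\]
Since $\log(2e/\beta)<11$,
\[
\sum_j|a_j|\le\sum_j\frac{(L/\beta)^L}{j!\,(L-j)!}=\frac{(2L/\beta)^L}{L!}\le\Big(\frac{2e}\beta\Big)^L\le k^{1/4}.
\]
Write $a_j^+$ and $a_j^-$ for the positive and negative parts of $a_j$, and let $M=\sum_ja_j^+$. Taking $f=1$ shows that $M=1+\sum_ja_j^-$. Let $\nu_\QQ$ put mass $a_j^+/M$ on $y_j$. Let $\nu_\PP$ put mass $a_j^-/M$ on $y_j$, and mass $1/M\ge k^{-1/4}$ on $1$. The interpolation formula says that these two measures have the same first $L$ moments.\qed

\subsection{Proof of Lemma~\ref{lem:accuracy}}

If $z=0$, then $\hat z_j=0$ for all $j$. So let $z>0$, and let $c_*$ be a color with $z_{c_*}=z$.

\medskip
\noindent\emph{Scales with $2^{-j}\le16z$.} Each $N_{j,c}$ stochastically dominates $\Bin(t_j,z)$. The Chernoff bound and a union bound give $\Pr(\hat z_j\le z-y)\le k\exp(-t_jy^2/(2z))$ for $y\ge0$. Integrating this tail,
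\[
\E(z-\hat z_j)_+^2\le\int_0^\infty\min\big(1,ke^{-t_jw/(2z)}\big)\,dw=\frac{2z(\log k+1)}{t_j}.
\]
Also $\hat z_j\le N_{j,c_*}/t_j$, so $\E(\hat z_j-z)_+^2\le z/t_j$. Together these give $\E(\hat z_j-z)^2\le4z\log(2k)/t_j$. Since $h_j$ is $1$-Lipschitz, these scales contribute at most
\[
2\sqrt{\frac{z\log(2k)}\theta}\sum_{j:\,2^{-j}\le16z}2^{-j/2}\le28\,z\sqrt{\frac{\log(2k)}\theta}.
\]

\medskip
\noindent\emph{Scales with $2^{-j}>16z$.} Here $h_j(z)=0$, and $h_j(\hat z_j)=0$ unless $N_{j,c_*}\ge\theta/2$. Since $2e\,2^jz<1/2$ and $\theta\ge4$, this event has probability at most
\[
\binom{t_j}{\theta/2}z^{\theta/2}\le(2e\,2^jz)^{\theta/2}\le(2e\,2^jz)^2\,2^{2-\theta/2}.
\]
As $h_j\le2^{-j}$, these scales contribute at most
\[
16e^2z^2\,2^{-\theta/2}\sum_{j:\,2^j<1/(16z)}2^j\le2e^2z\,2^{-\theta/2}\le\frac{15z}{\sqrt\theta}.
\]
Adding the two contributions and using $\log(2k)>1$ proves the lemma.\qed

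\subsection{Proof of Corollary~\ref{cor:apps}}

Throughout, $\mu$ is uniform.

For (a), accept exactly when the constraints among the sampled variables are satisfiable. An instance in which every assignment violates more than $\eps n^d$ constraints has $\val(\mu)>d!\,\eps$. Apply Theorem~\ref{thm:csp} with $\eta=1/2$, and note that $d^5/d!$ is bounded.

For (b), apply Theorem~\ref{thm:csp} with $\eta/8$ in place of $\eta$. With $s=O((\log k)^2/(\eta^4\eps))$ samples, the additive error is at most $\eta\eps/2$. Suppose that the conclusion of the theorem holds. If $\val(\mu)\le2\eps$, then $\val(\mu_s)\le2\eps(1+3\eta/8)$. If $\val(\mu)>2(1+\eta)\eps$, then $\val(\mu_s)>2\eps(1+\eta/2)$. So it suffices to threshold $\val(\mu_s)$.

For (c), take $k=2$ in Theorem~\ref{thm:color} and query all pairs of sampled vertices.\qed

\end{document}
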